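\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}

\title[Difference sets and codes in projective spaces]{New difference sets and asymptotically optimal codes in projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many new parameter families of abelian difference sets, and hence of optimal codes in complex projective spaces.
Their relative sizes are dense in $[0,1]$, and the method gives an explicit $(4131,945,216)$-difference set.
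We also determine the smallest coherence of $n$ unit vectors in dimension $d$ up to a factor $1+o(1)$: as $n-d\to\infty$, it is asymptotic to the Welch bound for all $n\leq d^2$ over $\C$ and for all $n=o(d^2)$ over $\R$.
Both results start from subsets of $\F_p^m$ whose nontrivial Fourier coefficients vanish or have a common modulus.
\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be $\R$ or $\C$.
The \textbf{coherence} of a list of unit vectors in $\K^d$ is the largest modulus of an inner product between two of them, and we write $\mu^\K_{n,d}$ for the smallest coherence of $n$ unit vectors.
A minimizer spans $n$ lines that are as far apart as possible, that is, an \textbf{optimal code} in projective space~\cite{conway96}.
In 1974, Welch~\cite{welch74} showed that for $n>d$,
\begin{equation}\label{eq:welch}
\mu^\K_{n,d}\geq\omega_{n,d}:=\sqrt{\frac{n-d}{d(n-1)}}.
\end{equation}
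Configurations that attain \eqref{eq:welch} are called \textbf{equiangular tight frames}.
For $d\geq2$, they require $n\leq d^2$ over $\C$ and $n\leq d(d+1)/2$ over $\R$.
They are the main source of provably optimal codes; see~\cite{fickus15} for a survey and~\cite{fickus19,fickus26,glazyrin26} for later developments.

The best-known examples come from much older objects.
A $d$-element subset $D$ of an abelian group of order $n$ is an \textbf{$(n,d,\lambda)$-difference set} if each nonzero element is a difference of two members of $D$ in exactly $\lambda$ ways.
The characters of the group, restricted to $D$, then form an equiangular tight frame~\cite{turyn65,xia05}.
Paley~\cite{paley33} and Singer~\cite{singer38} found infinite families in the 1930s, but new parameters have been rare.
When $n$ and $d-\lambda$ have a common factor, the known parameters form five families~\cite{jungnickel07}: the Hadamard family and those of McFarland~\cite{mcfarland73}, Spence~\cite{spence77}, Davis and Jedwab~\cite{davis97}, and Chen~\cite{chen97,chen98}.
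To our knowledge, none has been added since 1998.
Moreover, in all the families known to us, the densities $d/n$ accumulate only at $0$, at $1/q$ and $(q-1)/(2q)$ for prime powers $q$, and at the complementary values.

Away from special parameters, little is known exactly.
Even for $n=d+2$, the real cases $d\in\{5,6\}$ required the computer-assisted argument of Mixon and Parshall~\cite{mixon21}, who emphasize the large gaps between the solved cases.
One may ask instead for the leading term of $\mu^\K_{n,d}$.
Bukh and Cox~\cite{bukh20} showed that $\mu^\K_{n,d}/\omega_{n,d}$ is close to $1$ when $n-d$ is a large constant and $d\to\infty$.
When $n/d$ is a fixed rational number, Bryant and \'O~Cath\'ain~\cite{bryant15} came within a constant factor of \eqref{eq:welch}.
For $n$ near $d^2$, mutually unbiased bases give the leading term in prime power dimensions over $\C$~\cite{wootters89} and in dimensions $4^j$ over $\R$~\cite{calderbank97}.
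The approximate versions in other real dimensions have far fewer vectors or lose a constant factor; see~\cite{yang21}.

This paper addresses both the exact and the asymptotic problem.
For the first, write a prime power as $p^k=s+t$, and let $u$ be a large power of $p$ with $t\mid u-1$ and $s\mid u+1$.
Under a condition on the base-$p$ digits of $t$, Theorem~\ref{thm:main} provides abelian difference sets with parameters
\begin{equation}\label{eq:params}
(n,d,\lambda)=\big(p^kuh,\ u(ht+1),\ u(ht+1-u)\big),
\qquad
h:=\frac{u-1}{t}+\frac{u+1}{s}.
\end{equation}
Table~\ref{table} lists some of these families.
Theorem~\ref{thm:dense} deduces that \emph{the densities of abelian difference sets are dense in $[0,1]$}.
For the second problem, Theorem~\ref{thm:welch} shows that
\begin{equation}\label{eq:asymp}
\mu^\K_{n,d}=(1+o(1))\,\omega_{n,d}
\qquad\text{as } n-d\to\infty,
\end{equation}
provided that $n\leq d^2$ if $\K=\C$ and $n=o(d^2)$ if $\K=\R$.
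No arithmetic condition on $n$ or $d$ is needed.

Section~2 collects standard tools.
Section~3 builds sets with flat Fourier spectrum by repeatedly dividing an integer into nearly equal parts.
This reduces the existence of difference sets to a tiling problem in a vector space, which we solve by hand in one small case.
Section~4 proves that in large dimensions, it suffices to solve such tiling problems with integer weights of either sign.
We find these weights in Section~5.
Section~6 proves \eqref{eq:asymp}, and Section~7 lists what remains open.
None of the proofs uses a computer.

\section{Preliminaries}

Passing to Gram matrices, $\mu^\K_{n,d}$ is the minimum of $\max_{i\neq j}|G_{ij}|$ over positive semidefinite $G\in\K^{n\times n}$ with unit diagonal and rank at most $d$.
It is nondecreasing in $n$ and nonincreasing in $d$.
We also have $\mu^\C_{n,d}\leq\mu^\R_{n,d}$, and adding an orthogonal vector gives $\mu^\K_{n+1,d+1}\leq\mu^\K_{n,d}$.
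Real Hadamard matrices of order $2(q+1)$ exist for all odd primes $q$~\cite{paley33}, so the ratio of consecutive Hadamard orders tends to $1$.

\begin{table}
\begin{tabular}{ccccll}
$p^k$ & $t$ & $s$ & $u$ & condition & parameters\\ \hline
$q$ & $q-1$ & $1$ & $q^{j}$ & & complement of~\cite{mcfarland73}\\
$2q$ & $q-1$ & $q+1$ & $q^{2j+1}$ & $q\geq4$ even & \cite{chen98}\\
$q^2$ & $q-1$ & $q^2-q+1$ & $q^{6j+3}$ & $q\geq3$ & new\\
$9$ & $7$ & $2$ & $3^{6j}$ & & new\\
$16$ & $11$ & $5$ & $2^{20j+10}$ & & new\\
$32$ & $19$ & $13$ & $2^{36j+18}$ & & new
\end{tabular}
\medskip
\caption{Some families covered by Theorem~\ref{thm:main}. Here $q$ is a prime power and $j$ is sufficiently large. The density $d/n$ tends to $t/p^k$ as $j\to\infty$.\label{table}}
\end{table}

We recognize difference sets by their character sums.

\begin{prop}[see~\cite{turyn65}]\label{prop:turyn}
Let $D$ be a $d$-element subset of an abelian group of order $n$.
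If $|\sum_{x\in D}\chi(x)|=u$ for every nontrivial character $\chi$, then $D$ is an $(n,d,d-u^2)$-difference set.
\end{prop}

Throughout, $p$ is a prime, $\langle X\rangle$ denotes the $\F_p$-span of $X$, and a \textbf{line} in an $\F_p$-vector space is a one-dimensional subspace.
We use Weil's bound in the following form~\cite[Theorem~5.41]{lidl97}.
If $\eta$ is a multiplicative character of $\F_q$ of order $r>1$, and $g$ is a monic polynomial with $l$ distinct roots that is not an $r$th power, then $|\sum_z\eta(g(z))|\leq(l-1)\sqrt q$.

\begin{lem}\label{lem:weil}
Fix a finite $\F_p$-vector space $F$ and an integer $r\geq1$, and let $q$ be a sufficiently large power of $p$.
Let $\eta$ be a multiplicative character of $\F_q$ of order $r$, let $x_1,\ldots,x_l\in F$ span distinct lines, and let $\theta_1,\ldots,\theta_l$ be $r$th roots of unity.
Then some injective $\F_p$-linear map $L\colon F\to\F_q$ satisfies $\eta(L(x_i))=\theta_i$ for all $i$.
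\end{lem}

\begin{proof}
We may assume that every line is represented, so that injectivity is automatic.
Choose linear maps $L_0,L_1\colon F\to\F_q$ uniformly at random.
With probability $1-O(1/q)$, every $L_1(x_i)$ is nonzero and the ratios $c_i:=L_0(x_i)/L_1(x_i)$ are distinct.
Fix such maps and put $\theta_i':=\theta_i/\eta(L_1(x_i))$.
By Weil's bound,
\[
\sum_{z\in\F_q}\prod_{i=1}^l\bigg(1+\sum_{j=1}^{r-1}\Big(\frac{\eta(z+c_i)}{\theta_i'}\Big)^j\bigg)=q+O(\sqrt q).
\]
The points $z=-c_i$ contribute $O(1)$, and any other $z$ contributes only if $\eta(z+c_i)=\theta_i'$ for all $i$.
Hence such a $z$ exists, and we take $L=zL_1+L_0$.
\end{proof}

\section{Flat spectra from balanced splitting}

Fix $k\geq1$ and consider the rooted tree of depth $k$ in which each internal node $\nu$ has children $\nu j$ for $j\in\F_p$.
Given an integer $0\leq a\leq p^k$, we assign an integer \textbf{load} $a_\nu$ to each node.
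The root has load $a$, and the load of each internal node is divided among its children as evenly as possible.
By induction, each load at depth $i$ is $\lfloor a/p^i\rfloor$ or $\lceil a/p^i\rceil$.
In particular, each leaf has load $0$ or $1$.
We call $a$ \textbf{splittable} if the load of every internal node is $0$ or $\pm1$ modulo $p$, which is automatic for $p\leq3$.
A node is \textbf{active} if it is internal and its load is not divisible by $p$.

Now attach to each internal node $\nu$ a vector $\xi_\nu$ in a finite $\F_p$-vector space $V$.
Let $U_\nu^-$ be the span of the vectors attached to the proper ancestors of $\nu$, and put $U_\nu:=U_\nu^-+\langle\xi_\nu\rangle$.
If $\xi_\nu\notin U_\nu^-$ for every $\nu$ and the union
\begin{equation}\label{eq:S}
S=\bigcup_{\nu\text{ active}}(U_\nu\setminus U_\nu^-)
\end{equation}
is disjoint, we say that $S$ has \textbf{type $a$}.
Both conditions hold when the $\xi_\nu$ are linearly independent.

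Put $\zeta:=e^{2\pi\mathrm{i}/p}$.
For a function $g$ on the dual space $V^*$ and $\xi\in V$, write $\hat g(\xi):=\sum_xg(x)\zeta^{x(\xi)}$.

\begin{lem}\label{lem:split}
Suppose $a$ is splittable and $S\subseteq V$ has type $a$, and put $u:=|V|/p^k$.
Then there is $B\subseteq V^*$ with $|B|=ua$ such that $|\hat1_B(\xi)|=u$ for $\xi\in S$ and $\hat1_B(\xi)=0$ for all other $\xi\neq0$.
Moreover, $|S|=a(p^k-a)$.
\end{lem}

\begin{proof}
Each $x\in V^*$ determines a walk from the root to a leaf, which moves from $\nu$ to its child with label $x(\xi_\nu)$.
Let $B$ be the set of $x$ whose walk ends at a leaf of load $1$.
For $\nu$ at depth $i$, let $C_\nu$ be the set of $x$ whose walk visits $\nu$, and put $\rho_\nu:=a_\nu/p^{k-i}$.
Telescoping along the walk gives
\[
1_B=\frac{a}{p^k}+\sum_{\nu\text{ internal}}g_\nu,
\qquad
g_\nu:=\sum_{j\in\F_p}(\rho_{\nu j}-\rho_\nu)1_{C_{\nu j}}.
\]
Each $C_{\nu j}$ is a coset of the annihilator of $U_\nu$ and has size $|V|/p^{i+1}$.
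Thus $\hat g_\nu$ vanishes outside $U_\nu$.
For $\xi'\in U_\nu^-$, the value $x(\xi')$ is constant on $C_\nu$, and so for $c\in\F_p$,
\[
|\hat g_\nu(\xi'+c\xi_\nu)|=u\,\bigg|\sum_{j\in\F_p}\Big(a_{\nu j}-\frac{a_\nu}{p}\Big)\zeta^{cj}\bigg|.
\]
This is zero if $c=0$ or if $\nu$ is not active.
If $\nu$ is active, then $p-1$ of its children have the same load and the load of the last differs by one, so the value is $u$ for every $c\neq0$.
Since the union \eqref{eq:S} is disjoint, $B$ has the stated properties.
Finally, Parseval's identity reads $|V|ua=u^2a^2+u^2|S|$.
\end{proof}

We assemble these sets by the method of McFarland~\cite{mcfarland73}.
In the language of Davis and Jedwab~\cite{davis97}, the sets $B_\gamma$ below form a covering extended building set.

\begin{lem}\label{lem:assemble}
Suppose $t$ and $t+1$ are splittable, and $V\setminus\{0\}$ is partitioned into one set of type $t+1$ and $h-1$ sets of type $t$.
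Put $u:=|V|/p^k$.
Then for every abelian group $\Gamma$ of order $h$, the group $V^*\times\Gamma$ contains a $(p^kuh,\,u(ht+1),\,u(ht+1-u))$-difference set.
\end{lem}

\begin{proof}
Index the parts by $\Gamma$, giving the index $0$ to the part of type $t+1$.
Let $B_\gamma$ be the sets from Lemma~\ref{lem:split}, and put $D:=\bigcup_\gamma B_\gamma\times\{\gamma\}$.
The character sums over $D$ are $\sum_\gamma\chi(\gamma)\hat1_{B_\gamma}(\xi)$, where $\xi\in V$ and $\chi$ is a character of $\Gamma$.
If $\xi\neq0$, then exactly one term is nonzero, and it has modulus $u$.
If $\xi=0$ and $\chi$ is nontrivial, then the sum is $u+ut\sum_\gamma\chi(\gamma)=u$.
Now apply Proposition~\ref{prop:turyn}.
\end{proof}

The smallest case of the third row of Table~\ref{table} can be done explicitly.

\begin{thm}\label{thm:example}
The group $\Z_3^5\times\Z_{17}$ contains a $(4131,945,216)$-difference set.
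\end{thm}

\begin{proof}
Take $p=3$, $k=2$ and $t=2$.
Independent vectors $\xi,\xi_+,\xi_-$ determine the set $(\langle\xi,\xi_+\rangle\cup\langle\xi,\xi_-\rangle)\setminus\{0\}$ of type $2$.
Three distinct planes through a line, with that line removed, form a set of type $3$.

Let $\F_9=\F_3(\iota)$ with $\iota^2=-1$, and put $V:=\F_9\times\F_9\times\F_3$.
For $(x,y)\neq(0,0)$, call $y/x\in\F_9\cup\{\infty\}$ the slope of $(x,y,w)$.
Let $\gamma$ run over four representatives of $\F_9^\times/\{\pm1\}$, and let $z$ run over $\F_3$.
We use the $4+12$ sets of type $2$ determined by
\begin{align*}
\xi&=(0,\gamma,0), & \xi_\pm&=(\gamma,\pm\iota\gamma,0);\\
\xi&=(\gamma,z\gamma,0), & \xi_\pm&=(\pm\iota\gamma,\pm\iota(1+z)\gamma,1).
\end{align*}
Among the nonzero vectors with $w=0$, the first four sets partition those with slope outside $\F_3$, and the other twelve partition those with slope in $\F_3$.
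The vectors with $w=1$ in the latter sets are
\[
\Big(\pm\gamma(\iota+j),\ \pm\gamma\big(\iota+z(\iota+j)\big),\ 1\Big),\qquad j\in\F_3,
\]
with matching signs.
Their slopes $z+\iota/(\iota+j)$ are $z+1$, $z-1-\iota$ and $z-1+\iota$, so each $(x,y,1)$ with $x\neq0$ occurs exactly once.
What remains is $\{\pm(0,y,1):y\in\F_9\}$.
This is the set of type $3$ given by the planes $\langle(0,1,0),(0,j\iota,1)\rangle$ for $j\in\F_3$.
Lemma~\ref{lem:assemble} applies with $h=17$ and $u=27$.
\end{proof}

\section{Tiling vector spaces}

Let $\Omega$ be an $\F_p$-vector space of countably infinite dimension.
In this section and the next, a subspace means a finite-dimensional subspace of $\Omega$.
A \textbf{figure} is a finite subset of $\Omega\setminus\{0\}$ that is closed under multiplication by $\F_p^\times$.
Fix a figure $S$ with $p\nmid|S|$, and put $m:=\dim\langle S\rangle$.
A \textbf{tile} is the image of $S$ under an injective linear map $\langle S\rangle\to\Omega$, and a figure is \textbf{tileable} if it is a disjoint union of tiles.
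We regard indicator functions as functions on $\Omega\setminus\{0\}$, and we let $\Lambda$ denote the group of integer combinations of indicator functions of tiles.

Our aim is to turn a relation in $\Lambda$ into a tiling.
The first two lemmas are modeled on Wilson's constructions of block designs~\cite{wilson72,wilson75}.
The last step is a form of absorption, as used for graphs in~\cite{barber16} and for subspace designs in~\cite{keevash22}.

\begin{lem}\label{lem:full}
Let $W$ be a subspace of sufficiently large dimension with $|W|\equiv1\pmod{|S|}$.
Then $W\setminus\{0\}$ is tileable.
So is $(U\oplus W)\setminus U$ for every subspace $U$ with $U\cap W=0$ and $\dim U\geq m$.
\end{lem}

\begin{proof}
Identify $W$ with $\F_q$, and let $x_1,\ldots,x_r$ represent the lines in $S$.
Since $|S|=(p-1)r$ divides $q-1$, the group $\F_q^\times$ has a subgroup $C$ of index $r$, and $C$ contains $\F_p^\times$.
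Lemma~\ref{lem:weil} gives an injective linear map $L\colon\langle S\rangle\to\F_q$ that sends the $x_i$ to distinct cosets of $C$.
The tiles $cL(S)$ for $c\in C/\F_p^\times$ partition $W\setminus\{0\}$.

Next, identify $U$ with a field.
For each tile $P$ just constructed, choose an injective linear map $L_P\colon\langle P\rangle\to U$.
The tiles $\{x+yL_P(x):x\in P\}$ for $y\in U$ partition $P+U$.
\end{proof}

The next lemma lets us separate overlapping tiles by moving to a larger space.

\begin{lem}\label{lem:color}
Let $F$ and $W$ be subspaces with $F\cap W=0$, let $j\geq1$, and suppose $\dim W$ is sufficiently large in terms of $\dim F$ and $j$.
Then there is a map $\col\colon(F\setminus\{0\})+W\to\F_p^j$ that vanishes on $F\setminus\{0\}$ and has the following property.
For every tile $P\subseteq F$ and every $\F_p^\times$-invariant function $z\colon P\to\F_p^j$, the set
\[
P[z]:=\{x+w:x\in P,\ w\in W,\ \col(x+w)=z(x)\}
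\]
is tileable, and so is $P[0]\setminus P$.
\end{lem}

\begin{proof}
Identify $W$ with a field, and pick $\beta_1,\ldots,\beta_j\in W$ that are independent over $\F_p$.
Let $x_1,\ldots,x_l$ represent the lines of $F$.
A linear map $L\colon F\to W$ is a point of $W^{\dim F}$, and the $L(x_a)$ are pairwise nonproportional linear forms in this point.
For each nonzero $(\gamma_1,\ldots,\gamma_l)\in\langle\beta_1,\ldots,\beta_j\rangle^l$, the polynomial
\[
\sum_a\gamma_a\prod_{b\neq a}L(x_b)
\]
is nonzero, since $L(x_a)$ does not divide it when $\gamma_a\neq0$.
The product of all these polynomials and all the forms $L(x_a)$ has degree independent of $W$, so it is nonzero at some $L$ when $W$ is large.
This $L$ is injective, and the $jl$ elements $\beta_i/L(x_a)$ are independent over $\F_p$.
With $\Tr\colon W\to\F_p$ denoting the trace, define
\[
\col(x+w):=\big(\Tr(\beta_iw/L(x))\big)_{i=1}^j.
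\]
This map is invariant under $\F_p^\times$.

Consider the $jl$ functionals $L_0\mapsto\Tr(\beta_iL_0(x_a)/L(x_a))$ on the space of linear maps $L_0\colon F\to W$.
We claim that they are independent.
Given a relation with coefficients $b_{ia}\in\F_p$, substitute $L_0(x)=\phi(x)w$ with $\phi\in F^*$ and $w\in W$.
Since $w$ is arbitrary, $\sum_{i,a}b_{ia}\phi(x_a)\beta_i/L(x_a)=0$.
Hence $b_{ia}\phi(x_a)=0$ for all $\phi$, and so $b_{ia}=0$.

Given $P$ and $z$, we may therefore choose $L_0$ with $\col(x+L_0(x))=z(x)$ for all $x\in P$.
Then $P[z]$ is partitioned by the tiles $\{x+L_0(x)+yL(x):x\in P\}$, where $y$ runs over the elements of $W$ with $\Tr(\beta_iy)=0$ for all $i$.
When $z=0$ we take $L_0=0$, and the tile with $y=0$ is $P$ itself.
\end{proof}

\begin{lem}\label{lem:extend}
Let $U$ be a subspace with $U=0$ or $\dim U\geq m$, and let $T$ be a tileable figure disjoint from $U$.
Then $V\setminus(U\cup T)$ is tileable for every subspace $V\supseteq U\cup T$ of sufficiently large dimension with $|V|\equiv|U|\pmod{|S|}$.
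\end{lem}

\begin{proof}
Since $p\nmid|S|$, we may write $V=F\oplus W$ with $T\subseteq F=U\oplus W'$, where $\dim W'$ does not depend on $V$ and Lemma~\ref{lem:full} applies to both $W'$ and $W$.
Then $F\setminus U$ and $(U\oplus W)\setminus U$ are tileable.
It remains to tile $((F\setminus U)+W)\setminus T$.

Fix a tiling of $T$, and list the images of its tiles, with multiplicity, under all automorphisms of $F$ that preserve $U$.
These automorphisms act transitively on $F\setminus U$, so the list covers each element of $F\setminus U$ equally often.
Append copies of a tiling of $F\setminus U$ until this multiplicity is $p^j$ for some $j\geq1$.
Note that $j$ does not depend on $V$.

For each line of $F$ outside $U$, assign the $p^j$ elements of $\F_p^j$ bijectively to the members of the list that meet it.
If one of the original tiles of $T$ meets the line, give it the value $0$.
Each member $P$ of the list thereby receives a function $z_P$, and the sets $P[z_P]$ of Lemma~\ref{lem:color} partition $(F\setminus U)+W$.
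The original tiles of $T$ have $z_P=0$, and replacing $P[0]$ by $P[0]\setminus P$ for these tiles removes exactly $T$.
\end{proof}

\begin{thm}\label{thm:tiling}
Let $U$ be a subspace with $\dim U\geq m$, and let $R\subseteq U$ be a figure with $1_U-1_R\in\Lambda$.
Then $V\setminus(R\cup\{0\})$ is tileable for every subspace $V\supseteq U$ of sufficiently large dimension with $|V|\equiv|U|\pmod{|S|}$.
\end{thm}

\begin{proof}
For figures $X$ and $Y$, write $X\sim Y$ if for every subspace $F\supseteq X\cup Y$, there is a figure $C$ disjoint from $F$ such that both $X\cup C$ and $Y\cup C$ are tileable.
We call $C$ a witness.
Whenever we choose several witnesses, we take each one disjoint from the span of everything chosen before it.

The relation is symmetric by definition.
It is also reflexive: for each line in $X$ in turn, choose a tile through that line whose span meets the span of $F$ and the earlier tiles only in that line.

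Next, we claim that
\begin{equation}\label{eq:cancel}
P\setminus Q\sim Q\setminus P\quad\text{whenever $P$ and $Q$ are tileable.}
\end{equation}
By Lemma~\ref{lem:extend} with the zero subspace, we may enlarge the given $F$ so that tilings of $P$ and of $Q$ each extend to a tiling of $F\setminus\{0\}$.
Apply Lemma~\ref{lem:color} with $j=1$.
Let $z$ be $0$ on $P\cup Q$ and $1$ on the rest of $F\setminus\{0\}$, and put $Z:=\{x+w:\col(x+w)=z(x)\}$.
Then $Z\cap F=P\cup Q$.
The two tilings of $F\setminus\{0\}$ show that $Z\setminus P$ and $Z\setminus Q$ are tileable, so $Z\setminus F$ is a witness for \eqref{eq:cancel}.

For transitivity, let $C_1$ and $C_2$ witness $X\sim Y$ and $Y\sim X'$.
Applying \eqref{eq:cancel} to $Y\cup C_1$ and $Y\cup C_2$ gives $C_1\sim C_2$, with a witness $C_3$.
Then $C_1\cup C_2\cup C_3$ witnesses $X\sim X'$, because $X\cup C_1$, $C_2\cup C_3$, $X'\cup C_2$ and $C_1\cup C_3$ are all tileable.

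We now make the equivalence classes into a group.
Given a figure $X$ and a subspace $F\supseteq X$, reflexivity gives $C$ with $X\cup C$ tileable, and then $X'$ disjoint from $\langle F\cup C\rangle$ with $C\cup X'$ tileable.
By \eqref{eq:cancel}, $X\sim X'$.
Thus every class has a representative that avoids any given subspace.
Taking unions of witnesses shows that $\sim$ respects disjoint unions.
Hence the classes form a commutative monoid under disjoint union, in which every tileable figure represents the identity $[\emptyset]$.
It is a group, since $[X]+[C]=[\emptyset]$ above.

The assignment $1_X\mapsto[X]$ extends to a homomorphism from the free abelian group on the lines of $\Omega$, and its kernel contains $\Lambda$.
Therefore $A:=U\setminus(R\cup\{0\})$ satisfies $A\sim\emptyset$.
This means that there is a tileable figure $T$ disjoint from $U$ such that $A\cup T$ is tileable.
By Lemma~\ref{lem:extend}, the remaining set $V\setminus(U\cup T)$ is tileable as well.
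\end{proof}

\section{Difference sets of every limiting density}

In this section we apply Theorem~\ref{thm:tiling} to the sets of Section~3.

\begin{thm}\label{thm:main}
Let $p$ be a prime, and let $s$ and $t$ be positive integers with
\[
s+t=p^k,\qquad p\nmid t,\qquad t\not\equiv1\pmod{p^2}.
\]
If $p\geq5$, assume also that every base-$p$ digit of $t$ is $0$ or $p-1$.
Let $u$ be a sufficiently large power of $p$ with $t\mid u-1$ and $s\mid u+1$, and define $h$ by \eqref{eq:params}.
If $E$ is elementary abelian of order $p^ku$ and $\Gamma$ is any abelian group of order $h$, then $E\times\Gamma$ contains a difference set with the parameters \eqref{eq:params}.
\end{thm}

\begin{proof}
We compare the trees with root loads $t$ and $t+1$.
In both, every load at depth $i$ is $\lfloor t/p^i\rfloor$ or $\lfloor t/p^i\rfloor+1$.
The digit condition therefore makes $t$ and $t+1$ splittable.
Since $p\nmid t$, both values occur in the first tree at every depth $i\geq1$.

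Let $S,R\subseteq\Omega$ be sets of types $t$ and $t+1$, each built from linearly independent vectors.
By Lemma~\ref{lem:split}, $|S|=st$ and $|R|=(s-1)(t+1)$.
In particular $p\nmid|S|$, and we use the notation of Section~4 for this $S$.
The definition of $h$ is equivalent to
\begin{equation}\label{eq:count}
p^ku-1=|R|+(h-1)|S|.
\end{equation}
By \eqref{eq:S}, the indicator function of either set has the form
\begin{equation}\label{eq:expand}
\sum_{\nu\text{ internal}}c_\nu1_{U_\nu},
\qquad
c_\nu:=1_{\{\nu\text{ is active}\}}-\#\{\text{active children of }\nu\}.
\end{equation}
The coefficient $c_\nu$ depends only on the depth and load of $\nu$.

Call an integer combination $f$ of indicator functions of figures \textbf{stable} if $f\circ\sigma-f\in\Lambda$ for every automorphism $\sigma$ of $\Omega$.
Since automorphisms preserve $\Lambda$, the stable functions form a group that contains $\Lambda$ and is preserved by automorphisms.
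Write $N_i:=(p^i-1)/(p-1)$.

\emph{Step 1: $c_\nu1_{U_\nu}$ is stable for every internal node $\nu$ of the first tree.}
Assume this for the internal nodes strictly below $\nu$.
Replacing $\xi_\nu$ by a new independent vector gives another tile, and it changes only the terms of \eqref{eq:expand} that belong to $\nu$ and its descendants.
Subtracting the two tiles, we obtain $c_\nu(1_U-1_{U'})\in\Lambda$ for one pair of subspaces of dimension $\dim U_\nu$ that meet in codimension one.
By symmetry, this holds for all such pairs.
Any two subspaces of equal dimension are joined by a chain of such pairs, and the claim follows.

\emph{Step 2: If $cf$ is stable and $p\nmid c$, then $f$ is stable. Moreover, $1_U$ is stable whenever $\dim U\geq k$.}
Since $p\nmid t$, the first tree has an active node at depth $k-1$, and its coefficient is $1$.
Thus $1_U$ is stable when $\dim U=k$.
For a line $\ell$ in a subspace $Y$ of dimension $k+1$, we have
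\[
\sum_{\substack{\ell\subseteq U\subseteq Y\\ \dim U=k}}1_U=N_{k-1}1_Y+p^{k-1}1_\ell.
\]
Subtracting this identity for two lines of $Y$ gives $p^{k-1}(1_\ell-1_{\ell'})\in\Lambda$.
Hence $p^{k-1}f$ is stable for every $f$, which proves the first assertion.
If $\dim Y=i+1$, then the indicator functions of the hyperplanes of $Y$ sum to $N_i1_Y$.
As $p\nmid N_i$, the second assertion follows by induction.

\emph{Step 3: $1_R$ is stable.}
Each nonroot node of the second tree has the depth and load of some node of the first tree, so its term in \eqref{eq:expand} is stable by Step~1.
Consider the root.
If $p^2\mid t+1$, then neither it nor its children are active, and its term is zero.
Otherwise, our hypotheses imply that $p$ is odd and $t=pb\pm1$ with $p\nmid b$.
The root of the first tree then has $p-1$ children of load $b$.
Its coefficient is $1$ if $k=1$, and it is $2-p$ or $1-p$ if $k\geq2$.
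None of these is divisible by $p$, so Steps~1 and~2 show that $1_\ell$ is stable for every line $\ell$.
Thus the root term of the second tree is stable in either case.

\emph{Step 4: A stable function $f$ whose values sum to zero lies in $\Lambda$.}
Let $Y$ be a subspace of dimension $i$ that contains the support of $f$, and identify it with a field.
The $N_i$ functions $y\mapsto f(cy)$ for $c\in Y^\times/\F_p^\times$ sum to zero, and each is congruent to $f$ modulo $\Lambda$.
Hence $N_if\in\Lambda$.
Likewise $N_{i+1}f\in\Lambda$, and so $f=N_{i+1}f-pN_if\in\Lambda$.

If some power of $p$ satisfies the divisibility conditions on $u$, then arbitrarily large powers do.
Fix one such power $u_0$, with corresponding $h_0$, large enough that there is a subspace $U\supseteq R$ of size $p^ku_0$ and dimension at least $m$.
The function $1_U-1_R-(h_0-1)1_S$ is stable, and its values sum to zero by \eqref{eq:count}.
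By Step~4, $1_U-1_R\in\Lambda$.

Now let $V\supseteq U$ have size $p^ku$.
Since $s$ and $t$ are coprime, $u\equiv u_0\pmod{st}$.
For large $u$, Theorem~\ref{thm:tiling} partitions $V\setminus\{0\}$ into $R$ and tiles, and there are $h-1$ tiles by \eqref{eq:count}.
Each tile has type $t$ in $V$, because an injective linear map $\langle S\rangle\to V$ extends injectively to the span of all the $\xi_\nu$ once $V$ is large.
Similarly, $R$ has type $t+1$ in $V$.
Lemma~\ref{lem:assemble} completes the proof.
\end{proof}

It remains to see that the divisibility conditions can be met often.

\begin{thm}\label{thm:dense}
For all $0<\alpha<\beta<1$, there are infinitely many $n$ for which some abelian group contains an $(n,d,\lambda)$-difference set with $\alpha<d/n<\beta$.
\end{thm}

\begin{proof}
We take $p=3$.
Let $e$ be large.
Increasing $k$ by $2$ multiplies the least positive residue of $3^k$ modulo $2^e$ by $9$, unless that residue already exceeds $2^e/9$.
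Hence there is an odd $k=2^{e/3}+O(e)$ such that the least positive residue $b_0$ of $3^k-1$ modulo $2^e$ is at least $2^e/10$.
Put $X:=3^k$, so that $\log X\asymp2^{e/3}$.
By the Siegel--Walfisz theorem~\cite[Chapter~22]{davenport00}, the number of primes $s$ with
\[
\alpha X<X-s<\beta X,\qquad s\equiv1\pmod{2^e},\qquad s\equiv2\pmod 9
\]
is $\gg X/(2^e\log X)\gg2^{-4e/3}X$.

Suppose $t:=X-s$ has a prime factor $\ell\equiv1\pmod{2^e}$.
Then $t=\ell b$ with $b\equiv b_0\pmod{2^e}$, and for each $b$ there are at most $X/(2^eb)$ choices of $\ell$.
The number of such $s$ is therefore at most
\[
\frac{X}{2^e}\Big(\frac1{b_0}+\frac{1+\log X}{2^e}\Big)\ll2^{-5e/3}X.
\]
For large $e$, we may thus choose $s$ so that $t$ has no such factor.
Since also $t\equiv2\pmod4$, the order of $3$ modulo $t$ is $2^{e'}r$ with $r$ odd and $e'<e$.
In particular, $2^{e'}$ divides $(s-1)/2$.
By quadratic reciprocity, $3$ is a nonsquare modulo $s$.
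It follows that for every odd $j$, the power $u=3^{jr(s-1)/2}$ satisfies $t\mid u-1$ and $s\mid u+1$.
As $t\equiv7\pmod9$, Theorem~\ref{thm:main} applies for all large odd $j$, and $d/n=(ht+1)/(hX)\to t/X\in(\alpha,\beta)$.
\end{proof}

\section{The leading term of the optimal coherence}

In this section we prove \eqref{eq:asymp}.
We begin with bounded $n/d$, where we need only the first part of Lemma~\ref{lem:full} from Section~4.
The second half of the next proof is a variant of the construction of Steiner equiangular tight frames~\cite{fickus12}.

\begin{lem}\label{lem:linear}
If $n\to\infty$ and $d/n\to\rho\in(0,1)$, then $\limsup n(\mu^\R_{n,d})^2\leq(1-\rho)/\rho$.
\end{lem}

\begin{proof}
Take $p=2$, an odd $t$ with $t/2^k<\rho$, and $s:=2^k-t$.
By Lemma~\ref{lem:full}, there are arbitrarily large $V$ for which $V\setminus\{0\}$ is partitioned into $(|V|-1)/(st)$ sets of type $t$.
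Keep $h\sim|V|/(st)$ of them, where $h$ is the order of a real Hadamard matrix $H$, and let $B_1,\ldots,B_h$ and $u$ be given by Lemma~\ref{lem:split}.
For $\xi\in V$ and $1\leq a\leq h$, consider the vector
\[
\big((-1)^{x(\xi)}H_{ai}\big)_{1\leq i\leq h,\ x\in B_i}.
\]
These are $n_0:=|V|h$ vectors in dimension $d_0:=uth$.
Two of them are orthogonal if they have the same $\xi$, and otherwise their inner product has modulus at most $u$.
Normalizing gives unit vectors $\varphi_1,\ldots,\varphi_{n_0}$ of coherence at most $\mu_0:=1/(th)$.
Note that $d_0/n_0=t/2^k$, and $n_0\mu_0^2\to s/t$ as $|V|\to\infty$.

Now fix $V$.
Let $H'$ be a real Hadamard matrix of the least order $g$ with $n_0g^2\geq n$, and let $q$ be the least prime with $q\geq g$.
For large $n$ we have $q\geq n_0$.
For $1\leq i\leq n_0$, $y\in\F_q$ and $1\leq a\leq g$, take the unit vector
\[
g^{-1/2}\sum_{c=1}^gH'_{ac}\,e_c\otimes e_{y+ci}\otimes\varphi_i\ \in\ \R^g\otimes\R^{\F_q}\otimes\R^{d_0}.
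\]
Two such vectors with the same $i$ are orthogonal.
For $i\neq i'$, the equation $y+ci=y'+ci'$ has at most one solution $c$, so the coherence is at most $\mu_0/g$.
There are $n_0qg\geq n$ vectors, and the dimension $d_0qg\sim tn/2^k$ is eventually less than $d$.
Hence $\limsup n(\mu^\R_{n,d})^2\leq n_0\mu_0^2$.
Let $|V|\to\infty$, and then let $t/2^k\to\rho$.
\end{proof}

For larger $n$, we combine quadratic phase vectors so that their inner products become real.
The idea of steering the argument of a Gauss sum by the Hasse--Davenport relation is taken from Schmidt~\cite{schmidt19}.

\begin{lem}\label{lem:quadratic}
For every $\delta>0$ there is $c>0$ such that $\mu^\R_{n,d}\leq e^{2\delta}/\sqrt d$ whenever $d$ is sufficiently large and $n\leq cd^2$.
\end{lem}

\begin{proof}
Let $F$ be a finite $\F_5$-vector space.
Call $f\colon F\to\{0,\pm1\}$ \textbf{$\kappa$-flat} if it is $\F_5^\times$-invariant, its support $J$ is nonempty and omits $0$, and all of its Fourier coefficients $\hat f$ have modulus at most $\kappa\sqrt{|J|}$.
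We claim that such a function gives
\begin{equation}\label{eq:flat}
\mu^\R_{q^2,|J|q}\leq\frac{\kappa}{\sqrt{|J|q}}\quad\text{for every sufficiently large power $q$ of $25$.}
\end{equation}
Let $\psi$ be a nontrivial additive character of $\F_q$, and let $\eta$ be the quadratic character, which is trivial on $\F_5^\times$.
By Lemma~\ref{lem:weil}, there is a linear map $L\colon F\to\F_q$ with $\eta(L(x))=f(x)$ on $J$.
For $a,b\in\F_q$, take the vector
\[
\big(\psi(L(x)(ay^2+by))\big)_{x\in J,\ y\in\F_q}.
\]
Since $J=-J$, all inner products are real, so the Gram matrix is that of vectors in $\R^{|J|q}$.
Consider two vectors whose indices differ by $(a,b)\neq(0,0)$.
They are orthogonal if $a=0$.
Otherwise, evaluating the quadratic Gauss sum over $y$ shows that their inner product has modulus
\[
\sqrt q\,\bigg|\sum_{x\in J}\eta(L(x))\,\psi\Big(-\frac{b^2}{4a}L(x)\Big)\bigg|\leq\kappa\sqrt{|J|q}.
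\]
This proves \eqref{eq:flat}.

To find flat functions, let $\chi$ be the quartic character of $\F_5$ with $\chi(2)=\mathrm{i}$.
Its Jacobi sum is $\sum_x\chi(x)\chi(1-x)=-1-2\mathrm{i}$, so its Gauss sum has fourth power $5(-3+4\mathrm{i})$.
Put $Q:=5^{4l}$, and let $\chi_l$ be the composition of $\chi$ with the norm from $\F_Q$.
This character has order $4$ and is trivial on $\F_5^\times$.
By the Hasse--Davenport relation~\cite[Theorem~5.14]{lidl97}, its Gauss sum is
\[
\gamma_l=-\sqrt Q\,\Big(\frac{-3+4\mathrm{i}}{5}\Big)^l.
\]
The function $f:=\operatorname{Re}\chi_l$ takes values in $\{0,\pm1\}$ and has support of size $(Q-1)/2$.
Since $\chi_l$ is even, each nonzero Fourier coefficient of $f$ is $\pm\operatorname{Re}\gamma_l$ or $\pm\operatorname{Im}\gamma_l$.
The number $(-3+4\mathrm{i})/5$ is not an algebraic integer, so its powers are dense in the unit circle.
Taking $\arg\gamma_l$ near $\pi/4$, we see that for each $\kappa>1$, the function $f$ is $\kappa$-flat for arbitrarily large $l$.
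Its $j$th tensor power is then $\kappa^j$-flat, with $|J|=((Q-1)/2)^j$.

Since $\log2/\log25$ is irrational, there is $j_0$ such that every interval $[e^{-\delta}d,d]$ contains a number $2^{-j}25^a$ with $1\leq j\leq j_0$ and $a\in\Z$.
Fix $\kappa$ and $l$ as above with $\kappa^{j_0}\leq e^\delta$ and $(1-1/Q)^{j_0}\geq e^{-\delta}$.
For large $d$, apply \eqref{eq:flat} to the $j$th tensor power with $q:=25^a/Q^j$.
Then $e^{-2\delta}d\leq|J|q\leq d$, and the lemma follows with $c=e^{-4\delta}Q^{-2j_0}$.
\end{proof}

\begin{thm}\label{thm:welch}
Let $(n,d)$ run through any sequence of pairs of positive integers with $n-d\to\infty$.
\begin{itemize}
\item[(a)] If $n=o(d^2)$, then $\mu^\R_{n,d}/\omega_{n,d}\to1$.
\item[(b)] If $n\leq d^2$, then $\mu^\C_{n,d}/\omega_{n,d}\to1$.
\end{itemize}
\end{thm}

\begin{proof}
By \eqref{eq:welch}, only upper bounds are needed.
In both parts $d\to\infty$, and by passing to a subsequence, we may assume that $d/n\to\rho\in[0,1]$.
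Lemma~\ref{lem:linear} settles both parts when $0<\rho<1$.

Suppose $\rho=1$ and put $r:=n-d$, so that $\omega_{n,d}\sim\sqrt r/n$.
We use the blow-up construction of Bukh and Cox~\cite{bukh20}.
Fix an integer $c\geq2$, and let $G$ be the Gram matrix of an optimal configuration of $cr$ vectors in $\R^{(c-1)r}$.
Put $b:=\lfloor n/(cr)\rfloor$, and let $J_b$ be the $b\times b$ all-ones matrix.
The matrix $I+b^{-1}(G-I)\otimes J_b$ has unit diagonal, and its eigenvalues are those of $G$ together with copies of $1$.
It is therefore positive semidefinite with nullity at least $r$.
Since $b\to\infty$, Lemma~\ref{lem:linear} gives
\[
\mu^\R_{n,d}\leq\mu^\R_{bcr,\,bcr-r}\leq\frac1b\,\mu^\R_{cr,(c-1)r}\leq(1+o(1))\sqrt{\frac{c}{c-1}}\cdot\frac{\sqrt r}{n}.
\]
Letting $c\to\infty$ settles both parts in this case.

Finally, suppose $\rho=0$, so that $\omega_{n,d}\sim1/\sqrt d$.
Part (a) follows from Lemma~\ref{lem:quadratic}.
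For (b), let $q$ be the least prime with $q\geq d$.
The prime number theorem with its classical error term gives $r:=q-d=O(d/\log^2d)$.
For $(a,b)\in\F_q^2\setminus\{0\}$, the sum of $e^{2\pi\mathrm{i}(ay^2+by)/q}$ over $y\in\F_q$ has modulus at most $\sqrt q$.
Its sum over a random $r$-element set $T\subseteq\F_q$ thus has mean of modulus at most $r/\sqrt q$.
By Hoeffding's inequality for sampling without replacement~\cite{hoeffding63}, the real and imaginary parts each deviate from their means by more than $3\sqrt{r\log q}$ with probability at most $2q^{-9/2}$.
Hence for some $T$, all $q^2-1$ of these sums are $o(\sqrt q)$.
The $q^2\geq n$ vectors $d^{-1/2}(e^{2\pi\mathrm{i}(ay^2+by)/q})_{y\notin T}$ then have coherence at most $(1+o(1))/\sqrt d$.
\end{proof}

\section{Discussion}

The hypotheses of Theorem~\ref{thm:welch}(b) are essentially necessary.
If $n-d\geq2$ is fixed, then the bound of Bukh and Cox~\cite{bukh20} asymptotically exceeds $\omega_{n,d}$ by a constant factor.
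The same is true of Welch's fourth-moment bound~\cite{welch74} when $n\geq(1+\epsilon)d^2$.
Over $\R$, we do not reach the range $n\sim cd^2$ with $0<c\leq1/2$.
There \eqref{eq:asymp} holds when $d$ is a power of $4$~\cite{calderbank97}.
Does it hold for all $d$?
Our proof also gives no useful rate of convergence, and it would be interesting to know whether a power saving is possible.

We have not estimated how large $u$ must be in Theorem~\ref{thm:main}, and the threshold implicit in the proof is enormous.
Theorem~\ref{thm:example} suggests that the true threshold may be small.
For instance, the first case of the third row of Table~\ref{table} has parameters
\[
\big(q^5(q^2+2q+2),\ q^3(q^3+q^2-1),\ q^3(q^2-1)\big).
\]
For $q=2$ these are the Davis--Jedwab parameters $(320,88,24)$, and $q=3$ is Theorem~\ref{thm:example}.
Are they realized for every prime power $q$?

Finally, the digit condition for $p\geq5$ arises because each step of our splitting must have Fourier coefficients of modulus $0$ or $1$.
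Other ways to split may remove it.
One may also ask which other $p$-groups can replace the elementary abelian group $E$, as was done for the earlier families in~\cite{davis97}.

\end{document}
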